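\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\hG}{\widehat G}
\newcommand{\hh}{\widehat h}
\newcommand{\Ts}{\Theta_\star}
\newcommand{\He}{\mathrm{He}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
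\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator*{\argmax}{arg\,max}

\begin{document}
\title{Limit law for the number of atoms of the NPMLE at finite mixtures in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic distribution of the number of components fitted by the nonparametric maximum likelihood estimator (NPMLE) when the data come from a finite Gaussian mixture in $d$ dimensions and the means are constrained to a hypercube. Han, Shen and Wu proved that this number is bounded in probability and asked whether it has a limit law. We show that it converges in distribution, with all moments, for every finitely supported prior. The limit counts the zeros of a projected Gaussian field, with an explicit correction for true atoms on faces of codimension at least two. Its tail is $\exp\{-\Theta(k^{1+1/d}\log k)\}$. We also locate every fitted atom, which shows that the NPMLE recovers the prior at rate $n^{-1/2}$ in Wasserstein-1 distance. Convergence in distribution extends to general smooth identifiable kernels, including Poisson and Student mixtures.

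The main step is to prove that the limiting KKT function almost surely has finitely many zeros and that their count is stable under perturbation. Finiteness follows from Gaussian integration by parts, and stability from a dimension count.
\end{abstract}

\tableofcontents

\section{Introduction}

The nonparametric maximum likelihood estimator (NPMLE) \cite{KW} fits a mixture model without being told how many components to use. Let $\{p_\theta:\theta\in K\}$ be a family of densities, and write $p_G=\int p_\theta\dd G(\theta)$ for $G$ in the set $\mathcal P(K)$ of probability measures on $K$. Given independent observations $X_1,\dots,X_n$ from $p_{G_\star}$, an NPMLE is any
\[
\hG\in\argmax_{G\in\mathcal P(K)}\ell_n(G),\qquad \ell_n(G)=\sum_{i=1}^n\log p_G(X_i).
\]
The leading example is the Gaussian kernel, for which $p_\theta$ is the density of $N(\theta,I_d)$.

Some maximizer always has at most $n$ atoms \cite{Lin}, but the typical number is far smaller. For univariate Gaussian mixtures with a subgaussian prior it is $O_\Prob(\log n)$ \cite{PW}. Han, Shen and Wu \cite{HSW} recently treated Gaussian mixtures on a $d$-dimensional hypercube. They proved the bound $O_\Prob((\log n/\log\log n)^d)$ for all priors. For a fixed finitely supported $G_\star$, their structural adaptation theorem \cite[Theorem 1.2]{HSW} states that
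\begin{equation}\label{eq:HSW}
|\supp(\hG)|=O_\Prob(1).
\end{equation}
They left open whether $|\supp(\hG)|$ converges in distribution, and how a limit would depend on $G_\star$.

This paper strengthens \eqref{eq:HSW} in three ways.
\begin{enumerate}
\item \emph{Limit law.} For every $d$ and every finitely supported $G_\star$, with atoms allowed on the boundary, $|\supp(\hG)|$ converges in distribution and in all moments to an explicit functional $N$ of a Gaussian field.
\item \emph{Location of the atoms.} Each fitted atom either lies within $O_\Prob(n^{-1/2})$ of a true atom, or stays away from the true atoms and has weight of order $n^{-1/2}$.
\item \emph{Sharp tail.} We have $-\log\Prob(N\ge k)\asymp k^{1+1/d}\log k$ as $k\to\infty$, with constants depending only on $d$.
\end{enumerate}

\subsection{Model and main theorems}

Fix $d\ge1$, $M>0$, the cube $K=[-M,M]^d$, and
\[
G_\star=\sum_{j=1}^sw_j\delta_{\theta_j},\qquad w_j>0,\qquad \Ts=\{\theta_1,\dots,\theta_s\}\subset K,
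\]
with distinct $\theta_j$. Write $p_\star=p_{G_\star}$ and $L_\theta=p_\theta/p_\star$. Expectations under $p_\star$ and under the empirical measure are denoted by $\E_\star$ and $\E_n$. Throughout, the $p_\theta$ are positive densities on a Borel subset of a Euclidean space, with respect to a common measure, and they satisfy two conditions.
\begin{enumerate}[label=(R\arabic*)]
\item The map $\theta\mapsto p_\theta(x)$ is $C^\infty$ on $K$ for every $x$, and $\E_\star\norm{L_\cdot(X)}_{C^r}^2<\infty$ for every $r$.
\item If a continuous linear functional $\Lambda$ on $C^4(K)$ satisfies $\Lambda(p_\cdot(x))=0$ for almost every $x$, then $\Lambda=0$.
\end{enumerate}
These hold for the Gaussian kernel, for products of Poisson distributions with log-means $\theta$, and for multivariate Student location families (Appendix~\ref{app:kernels}).

Let $W$ be the centered Gaussian field on $K$ with covariance
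\begin{equation}\label{eq:cov}
\E[W(\theta)W(\theta')]=\E_\star[L_\theta L_{\theta'}]-1.
\end{equation}
Section~\ref{sec:KKT} associates with $W$ a projection $\hh$ onto the tangent cone of the model at $p_\star$, and a residual field $F\le0$ with zero set $Z\supseteq\Ts$. It also defines a multiplicity $N_j\ge1$ for each true atom. The limiting support size is
\begin{equation}\label{eq:N}
N=|Z\setminus\Ts|+\sum_{j=1}^sN_j.
\end{equation}
Let $\kappa_j$ be the number of coordinates of $\theta_j$ equal to $\pm M$. If all $\kappa_j\le1$, for instance if the true atoms are interior, then simply $N=|Z|$.

\begin{theorem}[Limit law]\label{thm:limit}
The variable $N$ is almost surely finite. For any measurable choice of NPMLE,
\[
|\supp(\hG)|\longrightarrow N\quad\text{in distribution as }n\to\infty.
\]
For the Gaussian kernel, moreover, $\E|\supp(\hG)|^p\to\E N^p<\infty$ for every $p>0$.
\end{theorem}

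The next result describes the atoms themselves.

\begin{theorem}[Location of the atoms]\label{thm:atoms}
The field $W$ and samples of all sizes $n$ can be realized on one probability space so that, almost surely, for all large $n$ the support of every NPMLE consists of exactly the following points.
\begin{enumerate}[label=(\alph*)]
\item For each $t\in Z\setminus\Ts$, one atom tending to $t$, with weight $(a_t+o(1))n^{-1/2}$, where $a_t>0$.
\item For each $j$, exactly $N_j$ atoms within $O(n^{-1/2})$ of $\theta_j$, with total weight $w_j+O(n^{-1/2})$.
\end{enumerate}
Here $N_j\le\max\{1,\kappa_j\}$, and $\Prob(N_j\ge2)>0$ if and only if $\kappa_j\ge2$. In particular, the Wasserstein-1 distance satisfies $\mathsf W_1(\hG,G_\star)=O_\Prob(n^{-1/2})$.
\end{theorem}

For Gaussian mixtures, combining \cite{ZV} with \eqref{eq:HSW} gives the rate $n^{-1/4}$ in this distance. Our rate is pointwise in $G_\star$, so it is consistent with the slower local minimax rates of \cite{HK}. That paper attains the pointwise rate $n^{-1/2}$ by first selecting the order; the NPMLE needs no such step.

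\begin{theorem}[Properties of the limit]\label{thm:law}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For an integer $k$, $\Prob(N=k)>0$ if and only if $k\ge s$. If all true atoms are interior, then
\[
\Prob(N=s)=\Prob(W^\circ\le0\text{ on }K)<\tfrac12,
\]
where $W^\circ=W-\E[W\mid W(\theta_j),\nabla W(\theta_j),\,j\le s]$.
\item The statistic $2\{\ell_n(\hG)-\ell_n(G_\star)\}$ converges in distribution to $\norm{\hh}^2$. The mean $\delta_\star=\E\norm{\hh}^2$ is finite, and
\[
\frac{1+\delta_\star}{d+1}\le\E N\le1+\delta_\star+(d-1)s.
\]
\item For the Gaussian kernel there are $c_d,C_d>0$, depending only on $d$, such that for all $k\ge k_0(K,G_\star)$,
\[
\exp\{-C_dk^{1+1/d}\log k\}\le\Prob(N\ge k)\le\exp\{-c_dk^{1+1/d}\log k\}.
\]
\end{enumerate}
\end{theorem}

For comparison, the proof of \eqref{eq:HSW} in \cite{HSW} bounds the probability of more than $CR^{2d}$ atoms by a quantity no smaller than $e^{-cR}$. This corresponds to a tail $\exp\{-ck^{1/(2d)}\}$.

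\subsection{Prior and related work}

As in \cite{HSW}, we split the KKT function into an empirical fluctuation and an estimation error. That paper then bounds the number of complex critical points. We instead pass to a limiting problem and solve it, and we do not use \eqref{eq:HSW}.

The limit of the likelihood ratio statistic is known. It was obtained for a point mass in \cite{AGM}, and for finite Gaussian and Poisson mixtures in \cite{ZV}, together with the parametric $\chi^2$ rate. We rederive these facts because we need convergence of the KKT function in $C^2$. Lemma~\ref{lem:cone} plays the role of the moment comparison inequalities in \cite{WY,ZV}. Weak limits for overfitted mixtures with a prescribed bound on the order are studied in \cite{LPRH}. Generic properties of the univariate NPMLE at a fixed sample size are studied in \cite{PS}.

Several of our tools come from elsewhere. The identity behind Lemma~\ref{lem:stein} is due, for finite-dimensional cones, to Meyer and Woodroofe \cite{MW}. Generic nondegeneracy through semialgebraic dimension is familiar in finite-dimensional optimization \cite{BDL}. Jiang \cite{Jiang} bounded the support of a randomly reweighted NPMLE by the Jacobian of a change of variables in the weights. Sections~\ref{sec:moments} and~\ref{sec:tail} apply this idea to the data and to the coordinates of $W$, respectively. Section~\ref{sec:moments} also builds on Wang's proof of almost sure uniqueness \cite{Wang}, which differentiates the optimal log-likelihood in the data.

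\paragraph{Notations}
We write $|\cdot|$ for Euclidean norms and cardinalities. The norm and inner product of $L_2(p_\star)$ are $\norm{\cdot}$ and $\ip{\cdot}{\cdot}$, and $\norm{\cdot}$ also denotes operator norms. The $r$-jet of a function at a point is the list of its partial derivatives of order at most $r$ there. Constants $c,C$ may depend on $K$, $G_\star$ and the kernel.

A coordinate $i$ is \emph{free} at $t\in K$ if $|t_i|<M$, and \emph{pinned} otherwise. The set of free coordinates is $I(t)$. When working near $t$, we reflect the pinned coordinates so that they increase into $K$.

For the Gaussian kernel, $\varphi=p_0$ and $r_G=p_G/\varphi$. With $\gamma=\max\{1,\sqrt d\,M\}$,
\begin{equation}\label{eq:r}
e^{-\gamma|x|-\gamma^2/2}\le r_G(x)\le e^{\gamma|x|},\qquad \nabla\log r_G(x)\in K,\qquad 0\preceq\nabla^2\log r_G(x)\preceq\gamma^2I.
\end{equation}
The last two hold because these derivatives are the posterior mean and covariance.

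\paragraph{Organization of the paper}
Section~\ref{sec:KKT} constructs $N$, Section~\ref{sec:outline} outlines the proof, and Section~\ref{sec:discussion} discusses the results. Sections~\ref{sec:finite}--\ref{sec:tail} establish the ingredients, which are combined in Section~\ref{sec:proofs}. Appendix~\ref{app:boundary} treats true atoms on the boundary, and Appendix~\ref{app:aux} contains auxiliary proofs.

\section{KKT function and optimality condition}\label{sec:KKT}

The KKT function of an NPMLE is $F_n(\theta)=\sqrt n\,(\E_n[p_\theta/p_{\hG}]-1)$. The first-order condition \cite{Lin}, \cite[Lemma 2.1]{HSW} reads
\begin{equation}\label{eq:KKTn}
F_n\le0\ \text{ on }K,\qquad F_n=0\ \text{ on }\supp(\hG).
\end{equation}
We now construct its limit.

\subsection{The limiting problem}

Let $S_\theta=L_\theta-1$, and let $\cH$ be the closed span of these functions in $L_2(p_\star)$. Define
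\[
\cB=\Big\{f\in C^4(K):\int f\dd G_\star=0\Big\},\qquad T:\cH\to\cB,\qquad Tg(\theta)=\ip{g}{S_\theta}.
\]
The map $T$ is injective. For a continuous functional $\Lambda$ on $C^4(K)$, the function $\Lambda(S):x\mapsto\Lambda(S_\cdot(x))$ lies in $\cH$ and satisfies $\ip{\Lambda(S)}{g}=\Lambda(Tg)$. By (R2), $\Lambda(S)=0$ only if $\Lambda$ is a multiple of $G_\star$. Thus $T\cH$ is dense in $\cB$, and $\sum_jw_jS_{\theta_j}=0$ is, up to scaling, the only linear relation among the $S_\theta$.

By (R1), $T$ is Hilbert--Schmidt into every $L_2$-Sobolev space on $K$, and hence compact into every $C^r(K)$. For any orthonormal basis $(e_i)$ of $\cH$ and independent standard normals $\xi_i$, the series $W=\sum_i\xi_iTe_i$ converges in $\cB$, almost surely and in mean square. It has covariance \eqref{eq:cov}, Cameron--Martin space $T\cH$, and topological support $\cB$. We refer to \cite{Bog} for standard facts on Gaussian measures.

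The tangent cone $\cC$ is the closure in $\cH$ of the convex cone $\{a(p_G/p_\star-1):a\ge0,\ G\in\mathcal P(K)\}$. The next lemma, proved in Appendix~\ref{app:cone}, represents its elements as functionals.

\begin{lemma}\label{lem:cone}
For each $h\in\cC$ there is a unique continuous linear functional $\Lambda_h$ on $C^2(K)$ with $\Lambda_h1=0$ and $\Lambda_h(Tg)=\ip hg$ for all $g\in\cH$. It equals $a(G-G_\star)$ when $h=a(p_G/p_\star-1)$. Furthermore:
\begin{enumerate}[label=(\roman*)]
\item $|\Lambda_h\phi|\le C\norm h\norm\phi_{C^2}$;
\item $\Lambda_h\phi\ge0$ if $\phi\ge0$ on $K$ and $\phi=0$ on $\Ts$;
\item if $h_n\to h$ weakly in $\cC$, then $\Lambda_{h_n}\phi\to\Lambda_h\phi$ for every $\phi\in C^2(K)$.
\end{enumerate}
\end{lemma}

For $f\in\cB$ define
\[
h(f)=\argmax_{h\in\cC}\big\{\Lambda_hf-\tfrac12\norm h^2\big\},\qquad F(f)=f-Th(f).
\]
The maximizer exists by (i), (iii) and weak compactness, and it is unique by strict concavity. For $h\in\cC$,
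\begin{equation}\label{eq:KKT}
h=h(f)\iff f-Th\le0\text{ on }K\ \text{ and }\ \Lambda_h(f-Th)=0.
\end{equation}
Necessity follows by differentiating in the directions $S_\theta$ and $\pm h$. For sufficiency, a nonpositive element of $\cB$ vanishes on $\Ts$, so (ii) gives $\Lambda_{h'}(f-Th)\le0$ for all $h'\in\cC$. The objective at $h'$ is then at most $\ip{h'}{h}-\frac12\norm{h'}^2\le\frac12\norm h^2$, which is its value at $h$.

The same sign property gives $(\Lambda_{h(f)}-\Lambda_{h(f')})(F(f)-F(f'))\ge0$. Expanding this inequality yields
\begin{align}
\norm{h(f)-h(f')}^2&\le C\big(\norm f_{C^2}+\norm{f'}_{C^2}\big)\norm{f-f'}_{C^2},\label{eq:cont}\\
\norm{h(f+Tg)-h(f)}^2&\le\ip{h(f+Tg)-h(f)}{g},\qquad g\in\cH,\label{eq:mono}
\end{align}
where \eqref{eq:cont} uses $\norm{h(f)}\le C\norm f_{C^2}$, a consequence of $\norm{h(f)}^2=\Lambda_{h(f)}f$. From now on,
\[
\hh=h(W),\qquad\Lambda=\Lambda_{\hh},\qquad F=F(W),\qquad Z=\{\theta\in K:F(\theta)=0\}.
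\]

\subsection{The limiting support size}

A local maximum $t$ of a $C^2$ function on $K$, or on an orthant, is \emph{nondegenerate} if the Hessian in the free coordinates is negative definite and the derivative in each pinned coordinate is strictly negative. Such a point has a neighborhood in which every sufficiently $C^2$-close function has \emph{at most one} local maximum. Indeed, any such maximum must lie on the face of $t$, where the function is locally strictly concave. Nondegenerate minima are defined by changing signs.

At a true atom, a pinned derivative of $F$ can vanish. We therefore set
\begin{gather*}
J_j=\{i:\partial_iF(\theta_j)=0\}\supseteq I(\theta_j),\qquad H_j=-\nabla^2_{J_jJ_j}F(\theta_j),\\
\cO_j=\{v\in\R^{J_j}:v_i\ge0\text{ for pinned }i\}.
\end{gather*}

\begin{proposition}\label{prop:nondeg}
Almost surely, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The set $Z$ is finite, and $\Lambda\phi=\sum_{t\in Z}a_t\phi(t)+\sum_jb_j\cdot\nabla\phi(\theta_j)$ for some $a_t\in\R$ and $b_j\in\R^{J_j}$.
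\item Each $t\in Z\setminus\Ts$ is a nondegenerate maximum of $F$, and $a_t>0$.
\item For each $j$ with $J_j\neq\emptyset$, we have $v^\top H_jv>0$ on $\cO_j\setminus\{0\}$, the vector $\beta_j=b_j/w_j$ is interior to $\cO_j$, and $(H_j,\beta_j)$ is regular in the sense of Appendix~\ref{app:boundary}.
\end{enumerate}
\end{proposition}

Finally, let $\mu_j$ be the solution of
\begin{equation}\label{eq:mu}
\text{minimize }\int v^\top H_jv\dd\mu(v)\quad\text{over probability measures $\mu$ on $\cO_j$ with mean $\beta_j$},
\end{equation}
and put $N_j=|\supp(\mu_j)|$. If $J_j=\emptyset$, we take $\mu_j=\delta_0$. Proposition~\ref{prop:atoms} shows that the solution exists and is unique almost surely. This completes the definition \eqref{eq:N}.

\section{Proof outline}\label{sec:outline}

We will show that $F_n\to F$ in $C^2$ under a suitable coupling. This alone does not control the number of atoms: many atoms could merge at a flat maximum of $F$, or have weights invisible in the limit. The proof rules this out in four steps.

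\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \emph{Finiteness.} Each zero $t$ of $F$ gives an eigenvector $S_t$, with eigenvalue one, of the derivative of $\hh$ with respect to the noise. The expected trace of this derivative is finite. Hence $Z$ is finite and $\hh$ is described by finitely many parameters.

\item \emph{Nondegeneracy.} The optimality conditions impose as many equations on $W$ as there are parameters. Any degeneracy adds an equation and so has probability zero. In particular, consider splitting an interior true atom at the scale $n^{-1/4}$ in a direction $v$. This creates one parameter, the variance. But it forces both $\partial_v^2F$ and $\partial_v^3F$ to vanish there, because $F\le0$. So it does not occur.

\item \emph{Stability.} Each point of $Z\setminus\Ts$ now attracts exactly one atom. At a true atom, $F$ may be locally maximal on $K$ without being concave. We magnify by $\sqrt n$ and arrive at the problem \eqref{eq:mu}.

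\item \emph{Moments and tails.} For the Gaussian kernel, we construct injective changes of variables whose Jacobians are large when there are many atoms. A density integrates to one, so such events must be rare.
\end{enumerate}

\section{Discussion}\label{sec:discussion}

\paragraph{Dependence on the true prior.}
The law of $N$ is determined by $G_\star$ and the covariance \eqref{eq:cov}. By Theorem~\ref{thm:law}, its smallest value is the true order, and in the Gaussian model the order of its tail is the same for all priors.

The law is not a function of $K$ and $s$ alone. Take the Gaussian kernel with $d=1$. For $G_\star=\delta_0$ we have $\Prob(N=1)<1/2$ for every $M$. For $G_\star=\delta_{-M}$, put $u=\theta+M$, so that $W=\sum_{j\ge1}\xi_ju^j/\sqrt{j!}$. For small enough $M$, \eqref{eq:KKT} gives $F=W$ if $\xi_1<0$, and $F=W-\xi_1u$ if $\xi_1>0>\xi_2$. In both cases $F<0$ for $u\in(0,2M]$. Hence $\liminf_{M\to0}\Prob(N=1)\ge3/4$.

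\paragraph{Other kernels.}
An analogue of \eqref{eq:HSW} for Poisson mixtures was anticipated in \cite[Section 4]{HSW}. Theorem~\ref{thm:limit} proves it for intensities bounded away from zero and infinity, and shows that analyticity of the kernel is not needed.

\paragraph{Further questions.}
\begin{itemize}
\item Theorem~\ref{thm:law}(c) concerns the limit law. Uniformly in $n$, we prove only that all moments are bounded. Does the same tail hold in finite samples?
\item Does $k^{-1-1/d}(\log k)^{-1}\log\Prob(N\ge k)$ converge? Our two constants do not match.
\end{itemize}

\section{Finiteness of the zero set}\label{sec:finite}

Let $V=\Span\{S_t:t\in Z\}$, which has dimension $|Z|-1$.

\begin{lemma}\label{lem:stein}
Almost surely there is a bounded operator $D$ on $\cH$ such that
\[
\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}\ip{h(W+\tau Tg)}{g'}=\ip{Dg}{g'},\qquad 0\le\ip{Dg}{g}\le\norm g^2
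\]
for all $g,g'\in\cH$, and $D$ is the identity on $V$. Moreover, $\E\tr D=\delta_\star<\infty$. Consequently $\E|Z|\le1+\delta_\star$.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, the map $g\mapsto h(W+Tg)$ is monotone and $1$-Lipschitz. By the theorems of Rademacher and Fubini, almost surely each $\ip{\hh}{e_i}$ is differentiable in $(\xi_1,\dots,\xi_m)$ for every $m$. The Lipschitz bound extends the derivative to all $g,g'$ by density. This defines $D$ and gives the two inequalities. In particular $\tr D=\sum_i\ip{De_i}{e_i}\in[0,\infty]$ does not depend on the basis.

Let $t\in Z$ and $\tau>0$. Since $\Lambda_{S_t}F=F(t)=0$, the criterion \eqref{eq:KKT} gives $h(W+\tau TS_t)=\hh+\tau S_t$. Thus $DS_t=S_t$, and $\tr D\ge|Z|-1$.

Gaussian integration by parts gives
\[
\E\sum_{i\le m}\ip{De_i}{e_i}=\E\sum_{i\le m}\xi_i\ip{\hh}{e_i}=\E\,\Lambda\Big(\sum_{i\le m}\xi_iTe_i\Big).
\]
By Lemma~\ref{lem:cone}(i) and $\norm{\hh}\le C\norm W_{C^2}$, the right side tends to $\E\Lambda W=\E\norm{\hh}^2<\infty$.
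\end{proof}

\begin{lemma}\label{lem:rep}
If $Z$ is finite, then
\begin{equation}\label{eq:rep}
\Lambda\phi=\sum_{t\in Z}\big\{a_t\phi(t)+b_t\cdot\nabla\phi(t)+\tr(A_t\nabla^2\phi(t))\big\}
\end{equation}
with symmetric $A_t$ and $\sum_ta_t=0$. For $t\notin\Ts$ we have $a_t\ge0$, $b_t=0$ and $A_t=0$. For $t\in\Ts$ and $I=I(t)$, the matrix $A_t$ is positive semidefinite and vanishes outside $I\times I$, we have $b_{t,i}\ge0$ for $i\notin I$, and
\begin{equation}\label{eq:compl}
b_{t,i}\,\partial_iF(t)=0\ \text{ for all }i,\qquad (A_t)_{II}\,\nabla^2_{II}F(t)=0.
\end{equation}
\end{lemma}

\begin{proof}
If $\phi$ vanishes near $Z$, then $-\lambda F\pm\phi\ge0$ for large $\lambda$. Since $\Lambda F=0$, Lemma~\ref{lem:cone}(ii) gives $\Lambda\phi=0$. A function with zero $2$-jets on $Z$ is a $C^2$-limit of such functions, by a cutoff. This proves \eqref{eq:rep}, and $\Lambda1=0$ gives $\sum_ta_t=0$.

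Now apply Lemma~\ref{lem:cone}(ii) to polynomials in $u=\theta-t$, multiplied by cutoffs with small support. For $t\notin\Ts$, every polynomial that is positive at $t$ is admissible, which gives the first claim. For $t\in\Ts$ and $c\in\R^d$, the polynomial $(c\cdot u)^2$ gives $A_t\succeq0$. For pinned $i$, the polynomial $u_i(1+c\cdot u)$ gives $b_{t,i}+2(A_tc)_i\ge0$ for all $c$. So $b_{t,i}\ge0$ and the $i$th row of $A_t$ vanishes.

Finally, $t$ maximizes $F$. Its free derivatives vanish, its pinned derivatives are nonpositive, and $\nabla^2_{II}F(t)\preceq0$. All terms of $\Lambda F=0$ are therefore nonpositive, so each is zero. This gives \eqref{eq:compl}.
\end{proof}

\section{Nondegeneracy of the limiting KKT function}\label{sec:nondeg}

Let $\nu=\binom{d+3}{3}$ be the dimension of a $3$-jet. To each $t\in Z$ attach the \emph{record} $(t,a_t,b_t,A_t,y_t)$, where $y_t\in\R^\nu$ is the $3$-jet of $F$ at $t$. We use standard properties of semialgebraic sets and their dimension \cite{BCR}.

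\begin{lemma}\label{lem:count}
Let $k\ge s$, and let $\Sigma_1,\dots,\Sigma_k$ be deterministic semialgebraic sets of records, each of dimension at most $\nu$, and at least one of dimension less than $\nu$. Suppose that for $j\le s$ the records in $\Sigma_j$ have $t=\theta_j$, and that $\Sigma_1$ is invariant under translation of the coordinate $a_t$. Then, almost surely, $Z$ cannot be listed as $k$ distinct points with records in $\Sigma_1,\dots,\Sigma_k$.
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of the elements of $\prod_l\Sigma_l$ with distinct points and $\sum_ta_t=0$. The last constraint eliminates the free coordinate $a_{\theta_1}$. So $\Sigma$ is a finite union of smooth manifolds of dimension at most $k\nu-2$.

For $\eta\in\Sigma$, define $\Lambda^\eta$ by \eqref{eq:rep} and put $h^\eta=\Lambda^\eta(S)$. This depends smoothly on $\eta$ by (R1). Let $Y(\eta)\in\R^{k\nu-1}$ list the $3$-jets of $W-Th^\eta$ at the $k$ points, minus the prescribed $y_t$, with the function value at $\theta_1$ omitted. The event in the lemma implies that $Y$ has a zero.

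The Gaussian field $Y$ is $C^1$. Its covariance at each $\eta$ is nonsingular, because the listed derivatives can be prescribed freely in $\cB$ and $T\cH$ is dense in $\cB$. Such a field almost surely has no zero; this is Bulinskaya's lemma \cite[Proposition 6.11]{AW}. Indeed, cover a compact coordinate patch by $O(\eps^{-(k\nu-2)})$ balls of radius $\eps$. On the event that the Lipschitz constant of $Y$ is at most a given number, each ball contains a zero with probability $O(\eps^{k\nu-1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
By Lemma~\ref{lem:stein}, $Z$ is finite. There are countably many choices for $|Z|$ and for the faces containing its points; fix one. We show that each record lies in a semialgebraic set of dimension $\nu$, and that each failure of the proposition confines one record to a subset of smaller dimension. Lemma~\ref{lem:count} then applies. Write $I=I(t)$.

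\emph{Points $t\notin\Ts$.} The pair $(t,a_t)$ has $|I|+1$ degrees of freedom. The jet satisfies the $|I|+1$ equations $F(t)=0$ and $\nabla_IF(t)=0$. The dimension is thus $\nu$. It drops under each of the conditions $a_t=0$, $\det\nabla^2_{II}F(t)=0$, and $\partial_iF(t)=0$ for a pinned $i$. This proves (b).

\emph{Points $t=\theta_j$.} The record splits into blocks. The pair $(a_t,F(t))$ lies on a line, since $F(t)=0$. By \eqref{eq:compl}, each pair $(b_{t,i},\partial_iF(t))$ lies on a union of two lines. If $\nabla^2_{II}F(t)$ has corank $r$, it ranges over a set of dimension $\binom{|I|+1}2-\binom{r+1}2$. The matrix $A_t$ is then supported on its kernel and contributes $\binom{r+1}2$. The other derivatives are unconstrained, so the total is again $\nu$.

If $r\ge1$, take $v\ne0$ in the kernel. Since $F(t+\tau v)\le0$ for small $\tau$ of both signs, $\partial_v^3F(t)=0$. So, given the other coordinates, the third derivatives lie in a proper linear subspace, and the dimension drops. Hence almost surely $r=0$ and $A_t=0$. With \eqref{eq:compl}, this proves (a).

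Now fix $J_j=J$. Then $b_t$ vanishes off $J$, and the entries of $(H_j,\beta_j)$ are among the $\nu$ free coordinates of the record. The dimension drops if a pinned coordinate of $\beta_j$ in $J$ is zero. By Lemma~\ref{lem:regular}, it also drops if $(H_j,\beta_j)$ is not regular. Finally, $v^\top H_jv\ge0$ on $\cO_j$ because $\theta_j$ maximizes $F$, and Lemma~\ref{lem:certificate}(i) makes this strict for $v\ne0$.
\end{proof}

\section{Convergence of the atoms}\label{sec:conv}

\subsection{Convergence of the KKT function}

Put $h_n=\sqrt n(p_{\hG}/p_\star-1)\in\cC$ and $\Lambda_n=\Lambda_{h_n}=\sqrt n(\hG-G_\star)$. Define
\begin{gather*}
W_n(\theta)=\sqrt n\,\E_nS_\theta,\qquad \eta_n=n^{-1/2}\max_{i\le n}\norm{L_\cdot(X_i)}_{C^2},\\
\eps_n=\max_{|\alpha|,|\alpha'|\le2}\ \sup_{\theta,\theta'\in K}\big|(\E_n-\E_\star)\,\partial^\alpha L_\theta\,\partial^{\alpha'}L_{\theta'}\big|.
\end{gather*}
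By (R1), $\eta_n\to0$ and $\eps_n\to0$ in probability, the latter by the uniform law of large numbers. The central limit theorem in a Sobolev space of high order gives $W_n\to W$ in distribution in $\cB$. By the Skorokhod coupling and transfer theorems \cite{Kal}, we may realize the samples so that $(W_n,\eps_n,\eta_n)\to(W,0,0)$ almost surely. We work with this coupling in the present section.

\begin{lemma}\label{lem:conv}
For every sample and every NPMLE,
\begin{equation}\label{eq:hn}
\eps_n+\eta_n\norm{W_n}_{C^2}\le c\quad\Longrightarrow\quad\norm{h_n}\le C\norm{W_n}_{C^2}.
\end{equation}
Almost surely, along every sequence of NPMLEs, $F_n\to F$ in $C^2(K)$, $\Lambda_n\phi\to\Lambda\phi$ for all $\phi\in C^2(K)$, and $2\{\ell_n(\hG)-\ell_n(G_\star)\}\to\norm{\hh}^2$.
\end{lemma}

\begin{proof}
Since $h_n(x)=\Lambda_n(L_\cdot(x))$, Lemma~\ref{lem:cone}(i) gives
\begin{gather*}
\max_i|h_n(X_i)|\le C\sqrt n\,\eta_n\norm{h_n},\\
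\norm{\E_n[h_nL_\cdot]-Th_n}_{C^2}\le C\eps_n\norm{h_n},\qquad\big|\E_nh_n^2-\norm{h_n}^2\big|\le C\eps_n\norm{h_n}^2.
\end{gather*}
The decomposition of the KKT function from \cite{HSW} is
\begin{equation}\label{eq:decomp}
F_n(\theta)=W_n(\theta)-\E_n\Big[\frac{h_nL_\theta}{1+h_n/\sqrt n}\Big].
\end{equation}
By \eqref{eq:KKTn}, $\Lambda_nF_n=-\sqrt n\int F_n\dd G_\star\ge0$. Applying $\Lambda_n$ to \eqref{eq:decomp} therefore gives
\[
\frac{\E_nh_n^2}{1+C\eta_n\norm{h_n}}\le\E_n\frac{h_n^2}{1+h_n/\sqrt n}\le\Lambda_nW_n\le C\norm{h_n}\norm{W_n}_{C^2}.
\]
Rearranging, as in Owen's argument for empirical likelihood \cite{Owen}, proves \eqref{eq:hn}.

Thus $\norm{h_n}$ is almost surely bounded. By \eqref{eq:decomp} and Cauchy--Schwarz, $F_n=W_n-Th_n+O(\eps_n+\eta_n)$ in $C^2$. Let $h\in\cC$ be the weak limit of a subsequence. Since $T$ is compact, $F_n\to W-Th$ in $C^2$ along it. Hence $W-Th\le0$, and $\Lambda_h(W-Th)=\lim\Lambda_nF_n\ge0$ by Lemma~\ref{lem:cone}(i),(iii). The reverse inequality holds by Lemma~\ref{lem:cone}(ii). So $h=\hh$ by \eqref{eq:KKT}, and the whole sequence converges.

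Finally, $\norm{h_n}^2=\Lambda_n(Th_n)\to\norm{\hh}^2$. A Taylor expansion gives
\[
2\{\ell_n(\hG)-\ell_n(G_\star)\}=2\Lambda_nW_n-(1+o(1))\E_nh_n^2\longrightarrow2\Lambda W-\norm{\hh}^2=\norm{\hh}^2.\qedhere
\]
\end{proof}

\subsection{Counting the atoms}

\begin{proposition}\label{prop:atoms}
Almost surely, each problem \eqref{eq:mu} has a unique solution, $N_j\le\max\{1,\kappa_j\}$, and statements (a) and (b) of Theorem~\ref{thm:atoms} hold.
\end{proposition}

\begin{proof}
Fix an outcome for which Proposition~\ref{prop:nondeg} and Lemma~\ref{lem:conv} hold, and any sequence of NPMLEs. Choose small disjoint closed balls $U_t$ around the points of $Z$. By \eqref{eq:KKTn} and $F_n\to F$, the atoms of $\hG$ approach $Z$, so eventually they lie in these balls. Testing $\Lambda_n\to\Lambda$ against smooth cutoffs gives
\begin{equation}\label{eq:mass}
\sqrt n\,\{\hG(U_t)-G_\star(U_t)\}\to a_t,\qquad\sqrt n\int_{U_{\theta_j}}(\theta-\theta_j)\dd\hG\to b_j.
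\end{equation}
For $t\notin\Ts$, nondegeneracy allows at most one atom in $U_t$, and $a_t>0$ forces at least one. This proves (a).

Fix $j$ and drop it from $J_j,\cO_j,H_j,\beta_j$. For $i\notin J$ and large $n$, we have $\partial_iF_n<0$ on $U_{\theta_j}$. So all atoms in this ball agree with $\theta_j$ outside $J$. If $J=\emptyset$, we are done. Otherwise, let $\mu^n$ be the law of $\sqrt n(\theta-\theta_j)$ under $\hG(\cdot\mid U_{\theta_j})$. It is carried by $\cO$, and its mean $\beta^n$ tends to $\beta$ by \eqref{eq:mass}.

For $v\in\cO$ with $\theta_j+v/\sqrt n\in U_{\theta_j}$, write
\[
g_n(v):=-nF_n(\theta_j+v/\sqrt n)=q_n(v)-\lambda_n(v),
\]
where $\lambda_n$ is affine and $q_n$ has zero $1$-jet at the origin. Then $g_n\ge0$, with equality on $\supp(\mu^n)$. Since $\nabla^2q_n(v)=-\nabla^2_{JJ}F_n(\theta_j+v/\sqrt n)$, we have $q_n(v)\to\frac12v^\top Hv$ in $C^2$ on bounded sets. By Proposition~\ref{prop:nondeg}(c), if the ball is small enough, then $q_n(v)\ge c'|v|^2$ on the whole domain for all large $n$, with some $c'>0$.

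Now $\lambda_n(\beta^n)=\int q_n\dd\mu^n\ge0$. Since $\beta$ is interior to $\cO$, the inequality $\lambda_n\le q_n$ bounds $\lambda_n$ from above on a ball of fixed radius around $\beta^n$. These two facts imply that the coefficients of $\lambda_n$ are bounded. On $\supp(\mu^n)$ we have $c'|v|^2\le\lambda_n(v)$, so these supports are uniformly bounded.

Every subsequence thus has a further subsequence along which $g_n\to g$ locally in $C^2$ and $\mu^n\to\mu$ weakly. The pair $(g,\mu)$ is a certificate for $(H,\beta)$, as defined in Appendix~\ref{app:boundary}. By Lemma~\ref{lem:certificate}, $\mu$ is the unique solution of \eqref{eq:mu} and has at most $\max\{1,\kappa_j\}$ atoms. By regularity, the zeros of $g$ are nondegenerate minima, each with positive $\mu$-mass. Hence $\mu^n$ eventually has exactly one atom near each zero of $g$, and no others. Since $\mu=\mu_j$ does not depend on the subsequence, (b) follows.

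The sequence of NPMLEs was arbitrary, so the conclusions hold for all NPMLEs simultaneously.
\end{proof}

\section{Uniform moment bounds}\label{sec:moments}

In this section and the next, the kernel is Gaussian.

\begin{proposition}\label{prop:moments}
For every $p>0$, $\sup_n\E|\supp(\hG)|^p<\infty$.
\end{proposition}

\subsection{Curvature of the optimal log-likelihood}

For $x\in(\R^d)^n$, put $u_G=\log(p_G/p_\star)$ and $\Phi(x)=\max_G\sum_iu_G(x_i)$. With $\tau=1/(2\gamma^2)$, the function $\psi(x)=|x|^2/2+\tau\Phi(x)$ is convex by \eqref{eq:r}. By Alexandrov's theorem \cite{EG}, $\Phi$ has a second-order Taylor expansion at almost every $x$.

Fix such an $x$ and a maximizer $G$. Then $\nabla_{x_i}\Phi=\nabla u_G(x_i)$. Let $\mathbf U$ be the block diagonal matrix with blocks $\nabla^2u_G(x_i)$, and let $\cV$ be the space of functions
\[
f_\phi(z)=\frac1{r_G(z)}\int\phi(\theta)e^{\theta\cdot z-|\theta|^2/2}\dd G(\theta),\qquad\phi\in L_\infty(G).
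\]
It contains the constants. It is invariant under the commuting operators
\begin{equation}\label{eq:R}
R_lf=r_G^{-1}\partial_l(r_Gf)=\partial_lf+(\partial_l\log r_G)f,\qquad l\le d,
\end{equation}
which multiply $\phi$ by the $l$th coordinate of $\theta$.

By \eqref{eq:KKTn}, $\sum_if_\phi(x_i)=n\int\phi\dd G$. If this is zero, then $(1+\eps\phi)G\in\mathcal P(K)$ for small $\eps$. Writing $f=f_\phi$, we get
\[
\Phi(x+\eps y)\ge\sum_iu_G(x_i+\eps y_i)+\sum_i\log\{1+\eps f(x_i+\eps y_i)\}.
\]
The two sides agree to first order in $\eps$. The second-order terms give
\begin{equation}\label{eq:hess}
y^\top(\nabla^2\Phi-\mathbf U)y\ge2\sum_iy_i\cdot\nabla f(x_i)-\sum_if(x_i)^2.
\end{equation}
Adding a constant to $f$ only decreases the right side, so \eqref{eq:hess} holds for all $f\in\cV$.

Suppose $f_\phi$ vanishes at all $x_i$. Scaling it in \eqref{eq:hess} shows that its gradient vanishes there too, and hence so does each $R_lf_\phi$. By iteration, all derivatives of the entire function $r_Gf_\phi$ vanish at $x_1$, so $\phi=0$. Evaluation at the data therefore embeds $\cV$ in $\R^n$, and $|\supp(G)|=\dim\cV$. We give $\cV$ the Euclidean norm inherited from $\R^n$. Define
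\[
B:\cV\to\R^{nd},\qquad Bf=(\nabla f(x_i))_{i\le n},\qquad\cD=\log\det(I+B^*B).
\]
Taking $f=B^*y$ in \eqref{eq:hess} yields
\begin{equation}\label{eq:BB}
\nabla^2\Phi\succeq\mathbf U+BB^*.
\end{equation}

\subsection{From curvature to the number of atoms}

\begin{lemma}\label{lem:support}
For almost every sample, $|\supp(\hG)|\le C\big(1+\cD+\log\E_ne^{C|X|}\big)^d$.
\end{lemma}

\begin{proof}
Compose \eqref{eq:R} with the orthogonal projection of $\R^n$ onto $\cV$. This writes $R_l$ as an operator of norm at most $M$ plus an operator $B_0$ with $B_0^*B_0\preceq B^*B$. The eigenvalues of $R_l$ are coordinates of atoms, so they lie in $[-M,M]$. Lemma~\ref{lem:matrix}, applied to each $l$, gives
\[
\norm{R^\alpha}\le(2e^{3\cD})^d(4M+4)^{|\alpha|}\qquad\text{for every multi-index }\alpha.
\]

Suppose $\dim\cV>\binom{m+d}d$. Average the degree-$m$ Taylor polynomials of $r_Gf$ at $x_1,\dots,x_n$. The result is a polynomial of degree at most $m$ that depends linearly on $f$, so it is zero for some nonzero $f\in\cV$. Averaging the full Taylor series then gives
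\[
f(x_i)=\sum_{|\alpha|>m}\sum_{j=1}^n\frac{r_G(x_j)}{n\,r_G(x_i)}\,\frac{(x_i-x_j)^\alpha}{\alpha!}\,(R^\alpha f)(x_j).
\]
Use \eqref{eq:r} and $|z^\alpha|/\alpha!\le\lambda^{-|\alpha|}e^{\lambda\sum_l|z_l|}$ with $\lambda=2d(4M+4)$. The matrix acting on $R^\alpha f$ has Frobenius norm at most $C\lambda^{-|\alpha|}\E_ne^{C|X|}$. There are at most $d^j$ multi-indices of order $j$. Taking norms therefore gives
\[
1\le C2^{-m}e^{3d\cD}\,\E_ne^{C|X|}.
\]
This fails once $m$ exceeds a constant multiple of $1+\cD+\log\E_ne^{C|X|}$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moments}}

It remains to bound the moments of $\cD$. For a finite convex function $\psi$ and a probability density $q$, one has $\int q(\nabla\psi)\det\nabla^2\psi\le1$, where $\nabla^2\psi$ is the Alexandrov Hessian \cite[Section 4]{McC}. With $q=p_\star^{\otimes n}$ and $u=u_{\hG}$, this reads
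\[
\E\Big[\det(I+\tau\nabla^2\Phi)\prod_i\frac{p_\star(X_i+\tau\nabla u(X_i))}{p_\star(X_i)}\Big]\le1.
\]
Since $\norm{\tau\mathbf U}\le\frac12$, \eqref{eq:BB} gives
\[
\log\det(I+\tau\nabla^2\Phi)\ge\log\det(I+\tau\mathbf U)+\log\det(I+\tfrac23\tau B^*B)\ge\tau\tr\mathbf U-\tau^2\norm{\mathbf U}_F^2+\tfrac23\tau\cD.
\]
Also $\nabla^2\log p_\star\succeq-I$. Writing $\cA=\Delta+\nabla\log p_\star\cdot\nabla$, we obtain
\begin{equation}\label{eq:expD}
\E e^{2\tau\cD/3-Y}\le1,\qquad Y=\Big|\sum_i\cA u(X_i)\Big|+\sum_i\big(|\nabla u(X_i)|^2+\norm{\nabla^2u(X_i)}_F^2\big).
\end{equation}

To bound $Y$, write $u=\log(1+\rho)$ with $\rho=h_n/\sqrt n$. By Lemma~\ref{lem:cone}(i), $\rho$ and its first two derivatives at $z$ are at most $Cn^{-1/2}\norm{h_n}e^{C|z|}$ in size. By \eqref{eq:r}, $1/(1+\rho(z))\le Ce^{C|z|}$ and $|\nabla u|\le2\gamma$. Hence
\[
\big(|\cA u-\cA\rho|+|\nabla u|^2+\norm{\nabla^2u}_F^2\big)(z)\le Cn^{-1}\norm{h_n}^2e^{C|z|}.
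\]
Moreover, $\sum_i\cA\rho(X_i)=\Lambda_n\widetilde W_n$, where $\widetilde W_n(\theta)=\sqrt n\,\E_n[\cA L_\theta]$. This process is centered, because $p_\star\cA L_\theta=\operatorname{div}(p_\star\nabla L_\theta)$. Thus
\[
Y\le C\norm{h_n}\norm{\widetilde W_n}_{C^2}+C\norm{h_n}^2\,\E_ne^{C|X|}.
\]

All derivatives in $\theta$ of $L_\theta(z)$ and $\cA L_\theta(z)$ grow at most exponentially in $|z|$. By the Sobolev and Marcinkiewicz--Zygmund inequalities, $\norm{W_n}_{C^2}$, $\norm{\widetilde W_n}_{C^2}$ and $\sqrt n\,\eps_n$ have moments of every order bounded in $n$. So does $n^{1/4}\eta_n$, by a union bound. The hypothesis of \eqref{eq:hn} therefore fails with probability smaller than any power of $1/n$. Since $\norm{h_n}\le C\sqrt n$ always, all moments of $\norm{h_n}$ are bounded. The same follows for $Y$, and then for $\cD$ by \eqref{eq:expD}. Lemma~\ref{lem:support} completes the proof.\qed

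\section{Tail of the limit law}\label{sec:tail}

Let $n_m=\binom{m+d}d$.

\begin{proposition}\label{prop:tail}
For all sufficiently large $m$,
\[
\Prob(|Z|\ge2n_m)\le\exp\{-\tfrac19n_m\,m\log m\},\qquad\Prob(|Z|\ge n_m)\ge\exp\{-C_dm^{d+1}\log m\}.
\]
\end{proposition}

\subsection{Hermite approximation}

Let $\He_\alpha$ be the probabilists' Hermite polynomials, so that $\partial_\theta^\alpha L_\theta|_{\theta=0}=\He_\alpha/r_{G_\star}$. By Cauchy--Schwarz, \eqref{eq:r} and Gaussian hypercontractivity,
\begin{equation}\label{eq:herm}
\norm{\He_\alpha/r_{G_\star}}+\norm{\He_\alpha}\le C\norm{\He_\alpha}_{L_4(\varphi)}\le C3^{|\alpha|/2}\sqrt{\alpha!}.
\end{equation}
Let $\cH_m\subset\cH$ be the span of the $\He_\alpha/r_{G_\star}$ with $1\le|\alpha|\le m$. Its dimension is at most $n_m-1$. For $g\in\cH$ orthogonal to $\cH_m$,
\[
Tg(\theta)=\sum_{|\alpha|>m}\frac{\ip g{\He_\alpha/r_{G_\star}}}{\alpha!}\Big(\theta^\alpha-\int\vartheta^\alpha\dd G_\star(\vartheta)\Big).
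\]
Thus $\norm{Tg}_{C^2}\le\norm g\sum_{j>m}C^j/\sqrt{j!}$. Together with Lemma~\ref{lem:cone}(i), this gives, for large $m$,
\begin{equation}\label{eq:width}
\norm{Tg}_{C^2}\le m^{-m/3}\norm g,\qquad|\ip hg|\le m^{-m/3}\norm h\norm g\qquad(g\perp\cH_m,\ h\in\cC).
\end{equation}
In particular, the union of the $\cH_m$ is dense in $\cH$. Choose the basis $(e_i)$ adapted to these spaces, and let $\xi^{(j)}$ collect the coordinates $\xi_i$ belonging to $\cH_{j+1}\ominus\cH_j$. Put
\[
Y_m=\sum_{j\ge m}j^{-j/12}|\xi^{(j)}|.
\]
Then $\E Y_m\to0$, and $Y_1$ has a Gaussian tail by Fernique's theorem.

\subsection{Upper bound}

Let $\tau=m^{m/8}$ and $\Omega_m=\{\norm{\hh}+Y_1\le m^{m/16}\}$. Since $\norm{\hh}\le C\norm W_{C^2}$, we have $\Prob(\Omega_m^c)\le C\exp(-cm^{m/8})$.

For $m'>m$, let $\Pi$ be the orthogonal projection onto $\cH_{m'}\ominus\cH_m$, and let $x=\sum_i\xi_i\Pi e_i$. Condition on the remaining coordinates. By \eqref{eq:mono}, the map $x\mapsto x+\tau\Pi\hh$ is Lipschitz and strongly monotone, hence injective. Its derivative is $A=I+\tau\Pi D\Pi$, acting on the range of $\Pi$. The area formula \cite{EG}, applied to the Gaussian density, gives
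\[
\E\Big[|\det A|\exp\big\{-\tau\ip x{\Pi\hh}-\tfrac12\tau^2\norm{\Pi\hh}^2\big\}\Big]\le1.
\]
On $\Omega_m$, \eqref{eq:width} gives $\tau\norm{\Pi\hh}\le1$ and $\tau|\ip x{\Pi\hh}|\le\tau m^{-m/4}\norm{\hh}Y_m\le1$. Therefore
\begin{equation}\label{eq:det}
\E\big[|\det A|\,\mathbf 1_{\Omega_m}\big]\le e^{3/2}\qquad\text{for every }m'.
\end{equation}

Since $\ip{Ag}g\ge\norm g^2$, all singular values of $A$ are at least one. If $|Z|\ge2n_m$, then $V\cap\cH_m^\perp$ contains a subspace $V_0$ of dimension $n_m$, on which $D$ is the identity. As $m'\to\infty$, $\Pi g\to g$ uniformly on the unit sphere of $V_0$. So for large $m'$, the space $\Pi V_0$ has dimension $n_m$, and $\ip{Ag}g\ge\frac\tau2\norm g^2$ on it. It follows that $|\det A|\ge(\tau/2)^{n_m}$. By \eqref{eq:det} and Fatou's lemma,
\[
\Prob(|Z|\ge2n_m)\le e^{3/2}(\tau/2)^{-n_m}+C\exp(-cm^{m/8}).
\]
This proves the first bound of Proposition~\ref{prop:tail}.

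\subsection{Lower bound}

Let $\pi$ be the uniform distribution on $K$, and put $h_0=p_\pi/p_\star-1$ and $f_0=Th_0$. Then $h(f_0)=h_0$ by \eqref{eq:KKT}. We claim that, for large $m$, almost surely
\begin{equation}\label{eq:claim}
\norm{W-f_0}_{C^2}\le m^{-3m}\quad\Longrightarrow\quad|Z|\ge n_m.
\end{equation}
If $|Z|<n_m$, some polynomial $P$ of degree at most $m$ vanishes on $Z$ and satisfies $\int P^2\dd\pi=1$. Then $\Lambda_{h_0}(P^2)=1$, while $\Lambda(P^2)=0$ by Proposition~\ref{prop:nondeg}(a). Expanding $P$ in Legendre polynomials shows that $P^2=\sum_{|\alpha|\le2m}c_\alpha\theta^\alpha$ with $\sum_\alpha|c_\alpha|\le C^m$. Since $\int\He_\alpha\,p_\theta=\theta^\alpha$, we have $\Lambda_h(\theta^\alpha)=\ip h{\He_\alpha}$ for all $h\in\cC$. So \eqref{eq:herm} gives $1\le C^mm^m\norm{\hh-h_0}$. On the other hand, \eqref{eq:cont} gives $\norm{\hh-h_0}\le Cm^{-3m/2}$. This contradiction proves \eqref{eq:claim}.

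By the Cameron--Martin formula and symmetry, the event on the left of \eqref{eq:claim} has probability at least $e^{-\norm{h_0}^2/2}\,\Prob(\norm W_{C^2}\le m^{-3m})$. Take $l=16m$. By \eqref{eq:width},
\[
\norm W_{C^2}\le Cn_l\max_{i\le\dim\cH_l}|\xi_i|+m^{-4m}Y_l.
\]
The two terms are independent. For large $m$, the event that $Y_l\le1$ and all these $|\xi_i|$ are at most $m^{-4m}$ has probability at least $\frac12(m^{-4m}/2)^{n_l}$. On it, $\norm W_{C^2}\le m^{-3m}$. Since $n_l\le(17m)^d$, the second bound of Proposition~\ref{prop:tail} follows.\qed

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:limit}}

By Lemma~\ref{lem:stein} and Proposition~\ref{prop:atoms},
\begin{equation}\label{eq:NZ}
|Z|\le N\le|Z|+(d-1)s<\infty.
\end{equation}
Under the coupling of Section~\ref{sec:conv}, almost surely every NPMLE has exactly $N$ atoms for all large $n$. This gives convergence in distribution. For the Gaussian kernel, Proposition~\ref{prop:moments} makes every power of $|\supp(\hG)|$ uniformly integrable.\qed

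\subsection{Proof of Theorem~\ref{thm:atoms}}

Proposition~\ref{prop:atoms} gives (a), (b) and the bound on $N_j$. Moving the atoms in (b) to $\theta_j$ costs $O(n^{-1/2})$, and the resulting measure is within $O(n^{-1/2})$ of $G_\star$ in total variation. This proves the Wasserstein bound.

It remains to show that $\Prob(N_j\ge2)>0$ when $\kappa_j\ge2$. Let coordinates $1$ and $2$ be pinned at $\theta_j$. Write $u=\theta-\theta_j$ and $b=(1,\dots,1)$ in the reflected coordinates, and set
\[
F_0=-(|u|^2+4u_1u_2)\prod_{i\ne j}|\theta-\theta_i|^2,\qquad h_0=b\cdot\nabla_\theta S_\theta|_{\theta=\theta_j},\qquad f_0=F_0+Th_0.
\]
Moving the atom $\theta_j$ of $G_\star$ in the direction $b$ shows that $h_0\in\cC$. So $h(f_0)=h_0$ by \eqref{eq:KKT}.

With positive probability $W$ lies in any given neighborhood of $f_0$ in $\cB$. By \eqref{eq:cont}, $\hh$ is then close to $h_0$, and $F$ is close to $F_0$ in $C^2$. Since $\nabla F(\theta_j)\cdot u\le0$ on $K$, Taylor's formula gives $F\le-c|u|^2$ on a fixed neighborhood of $\theta_j$ in $K$. Hence $b_j=\Lambda(\chi u)$ for a fixed cutoff $\chi$, and $b_j$ is close to $b$ by Lemma~\ref{lem:cone}(iii). In particular, $J_j=\{1,\dots,d\}$.

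The form $H_j$ is negative in the direction $(1,-1,0,\dots,0)$. Splitting $\delta_{\beta_j}$ symmetrically in this direction lowers the objective in \eqref{eq:mu}. So $\mu_j$ is not a point mass.\qed

\subsection{Proof of Theorem~\ref{thm:law}}

(a) Clearly $N\ge s$. Given $k\ge s$, choose a set $Z_0\supseteq\Ts$ of $k$ points in $K$, and put
\[
F_0=-\prod_{t\in Z_0}|\theta-t|^2,\qquad h_0=\sum_{t\in Z_0\setminus\Ts}S_t,\qquad f_0=F_0+Th_0.
\]
Then $h(f_0)=h_0$. When $W$ is close to $f_0$, the function $F$ is strictly concave on fixed small balls around $Z_0$ and negative elsewhere. Each ball thus contains at most one zero. For $t\in Z_0\setminus\Ts$, a bump function $\chi$ at $t$ has $\Lambda_{h_0}\chi=1$. So $\Lambda\chi>0$, and the ball around $t$ does contain a zero. Each $H_j$ is positive definite, so $N_j=1$ by Jensen's inequality. Hence $N=k$ with positive probability.

Suppose all true atoms are interior. Perturbing the weights and locations of $G_\star$ shows that the span $\mathcal L$ of the $S_{\theta_j}$ and $\partial_iS_{\theta_j}$ is contained in $\cC$. We have $W^\circ=W-Th^\circ$, where $h^\circ$ is the unique element of $\mathcal L$ for which this difference has zero $1$-jets on $\Ts$. If $N=s$, then $\hh\in\mathcal L$ by Proposition~\ref{prop:nondeg}(a), so $W^\circ=F\le0$. Conversely, if $W^\circ\le0$, then $\hh=h^\circ$ by \eqref{eq:KKT}. Proposition~\ref{prop:nondeg}(b) then gives $Z=\Ts$, so $N=s$.

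The field $W^\circ$ is symmetric, and its support is the subspace of $\cB$ with zero $1$-jets on $\Ts$. It is therefore almost surely nonzero, and takes both signs with positive probability. This gives $\Prob(W^\circ\le0)<1/2$.

(b) The convergence is part of Lemma~\ref{lem:conv}. The upper bound follows from Lemma~\ref{lem:stein} and \eqref{eq:NZ}.

For the lower bound, Proposition~\ref{prop:nondeg}(b),(c) imply $F\le-c'\operatorname{dist}(\cdot,Z)^2$ for a random $c'>0$. If $Tg$ has zero $1$-jets on $Z$, then $F+\tau Tg\le0$ for small $|\tau|$, and $\Lambda(Tg)=0$. By \eqref{eq:KKT}, $h(W+\tau Tg)=\hh$, so $Dg=0$. These $g$ form a subspace of codimension at most $(d+1)|Z|-1$. Thus $\tr D\le(d+1)N-1$, and we take expectations.

(c) Combine Proposition~\ref{prop:tail} with \eqref{eq:NZ}. For the upper bound, take the largest $m$ with $2n_m\le k-(d-1)s$. For the lower bound, take the smallest $m$ with $n_m\ge k$. In both cases $m$ is within constant factors, depending only on $d$, of $k^{1/d}$ for large $k$.\qed

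\appendix

\section{Boundary case}\label{app:boundary}

Fix finite sets $I\subseteq J$ with $J\ne\emptyset$, and let $\cO=\{v\in\R^J:v_i\ge0\text{ for }i\notin I\}$. Let $H$ be a symmetric $J\times J$ matrix and $\beta\in\R^J$. A \emph{certificate} for $(H,\beta)$ is a pair $(g,\mu)$ such that:
\begin{itemize}
\item $g$ is a polynomial of degree at most two, with Hessian $H$, and $g\ge0$ on $\cO$;
\item $\mu$ is a probability measure with mean $\beta$, carried by $Z_g=\{v\in\cO:g(v)=0\}$.
\end{itemize}
We call $(H,\beta)$ \emph{regular} if all principal minors of $H$ are nonzero and, for every certificate, the points of $Z_g$ are affinely independent, have positive $\mu$-mass, and are nondegenerate minima of $g$ on $\cO$.

\begin{lemma}\label{lem:regular}
The pairs that are not regular form a semialgebraic set of positive codimension.
\end{lemma}

\begin{proof}
We may restrict to the open set of polynomials $g$ whose Hessian has nonzero principal minors. For $I\subseteq P\subseteq J$, the restriction of $g$ to $\R^P$ has a unique critical point $v_P(g)$. The critical value $\gamma_P(g)=g(v_P(g))$ is smooth in $g$, with differential $\dot g\mapsto\dot g(v_P)$.

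If $g\ge0$ on $\cO$, a zero of $g$ in the relative interior of the face spanning $\R^P$ equals $v_P(g)$. Hence $|Z_g|\le2^{|J|}$, and the nonregular pairs form a semialgebraic set by the Tarski--Seidenberg theorem. It suffices to show that this set is null.

For a family $\cF$ of index sets, let $\cM_\cF$ consist of those $g$ such that $\gamma_P(g)=0$ for $P\in\cF$, and polynomials of degree at most two can take arbitrary values at the points $(v_P(g))_{P\in\cF}$. This is a manifold of codimension $|\cF|$. Its tangent space consists of the $\dot g$ vanishing at these points.

\emph{Affine independence.} Suppose $Z_g$ is affinely dependent, and let $(v_P)_{P\in\cF}$ be a minimal dependent subset. It has at least three points. Given one of them, split the others into two nonempty groups. By minimality, for each group some affine function vanishes on the group and equals one at the given point. Their product shows that quadratic polynomials interpolate on the subset, so $g\in\cM_\cF$.

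Affine functions do not interpolate on a dependent set. Hence some quadratic form agrees with no affine function there, and it is not the quadratic part of any tangent vector. So $H$ is a critical value of the map $g\mapsto\nabla^2g$ on $\cM_\cF$. By Sard's theorem, such $H$ form a null set.

\emph{Positive masses and nondegeneracy.} Now let $Z_g=(v_P)_{P\in\cF}$ be affinely independent. Let $\cM'$ be the open subset of $\cM_\cF$ on which these points are affinely independent. The pair $(H,\beta)$ is the image of $g$ and the weights $\omega$ of $\mu$ under
\[
\cM'\times\Big\{\omega\in\R^\cF:\sum_P\omega_P=1\Big\}\ni(g,\omega)\longmapsto\Big(\nabla^2g,\ \sum_P\omega_Pv_P(g)\Big).
\]
This is a smooth map between manifolds of equal dimension, so it sends null sets to null sets. The condition $\omega_P=0$ defines a null set.

The condition $\partial_ig(v_P)=0$ with $i\notin P$ also defines a null set. To see this, let $\lambda$ be affine, equal to one at $v_P$ and zero at the other points. Then $\dot g(v)=v_i\lambda(v)$ is a tangent vector. It vanishes on $\R^P$, so it does not move $v_P$, and the derivative of $\partial_ig(v_P)$ along it equals one.

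Finally, at a minimum the matrix $H_{PP}$ is positive semidefinite and nonsingular, hence positive definite.
\end{proof}

\begin{lemma}\label{lem:certificate}
Let $(H,\beta)$ be regular.
\begin{enumerate}[label=(\roman*)]
\item If $v^\top Hv\ge0$ on $\cO$, then $v^\top Hv>0$ on $\cO\setminus\{0\}$.
\item If $(g,\mu)$ is a certificate, then $\mu$ is the unique minimizer of $\int v^\top Hv\dd\mu$ among probability measures on $\cO$ with mean $\beta$, and $|\supp(\mu)|\le\max\{1,|J\setminus I|\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A zero $v$ in the relative interior of the face spanning $\R^P$ satisfies $H_{PP}v=0$, so $v=0$.

(ii) For a competitor $\mu'$, we have $\frac12\int v^\top Hv\dd(\mu'-\mu)=\int g\dd\mu'\ge0$. Equality forces $\mu'$ to be carried by $Z_g$, and then $\mu'=\mu$ by affine independence.

Write $g(v)=\frac12v^\top Hv-c\cdot v+e$ and $\kappa=|J\setminus I|$. Every $v\in Z_g$ lies in the $\kappa$-dimensional affine space $\{v:(Hv-c)_I=0\}$. It also satisfies $v\cdot\nabla g(v)=0$, which with $g(v)=0$ gives $c\cdot v=2e$. Thus $|Z_g|\le\kappa+1$, and equality implies that $c\cdot v$ is constant on that affine space. In this case $c=Hz$ for some $z\in\R^I$, so $g(z+v)=g(z)+\frac12v^\top Hv$. Since $z+\cO=\cO$ and $g\ge0$ there, part (i) shows that $z$ is the only minimum. So equality requires $\kappa=0$.
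\end{proof}

\section{Proof of auxiliary results}\label{app:aux}

\subsection{Examples of kernels}\label{app:kernels}

For the Gaussian and Poisson kernels, $\norm{L_\cdot(x)}_{C^r}\le C_re^{C|x|}$, and $p_\star$ has all exponential moments. For a Student kernel this norm is bounded. Thus (R1) holds.

Suppose $\Lambda(p_\cdot(x))=0$ for almost every $x$. In the Gaussian case, differentiating in $x$ shows that $\Lambda$ annihilates $e^{-|\theta|^2/2}$ times any polynomial. In the Poisson case, it annihilates $\exp(-\sum_ie^{\theta_i})$ times any polynomial in the $e^{\theta_i}$. In the Student case, the Fourier transform of $\Lambda$ is entire and vanishes near the origin, where the characteristic function of the kernel does not. So $\Lambda$ annihilates all polynomials. Each of these families is dense in $C^4(K)$, which gives (R2).

\subsection{Proof of Lemma~\ref{lem:cone}}\label{app:cone}

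Uniqueness holds because $\R1+T\cH$ is dense in $C^2(K)$. First let $h=a(p_G/p_\star-1)$ and $\Lambda_h=a(G-G_\star)$. The defining identities and (ii) are immediate.

Let $Q(\theta)=\prod_j|\theta-\theta_j|^2$. Choose polynomials $q_1=Q,q_2,\dots,q_r$ and a bounded linear map $\mathcal I$ from $C^2(K)$ to their span, such that $\mathcal I\phi$ and $\phi$ have the same $1$-jets on $\Ts$. Taylor's formula gives $|\phi-\mathcal I\phi|\le C\norm\phi_{C^2}Q$. By (ii), $|\Lambda_h(\phi-\mathcal I\phi)|\le C\norm\phi_{C^2}\Lambda_hQ$. Hence the norm of $\Lambda_h$ in the dual of $C^2(K)$ satisfies
\[
\norm{\Lambda_h}\le C_1\max_{i\le r}|\Lambda_hq_i|.
\]
By density, each $q_i$ is within $1/(2C_1)$ in $C^2$ of a constant plus $Tg_i$, for some $g_i\in\cH$. Then $|\Lambda_hq_i|\le\norm{g_i}\norm h+\norm{\Lambda_h}/(2C_1)$. This gives $\norm{\Lambda_h}\le2C_1\max_i\norm{g_i}\,\norm h$, which is (i).

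If such elements $h_n$ converge to $h\in\cC$, the functionals $\Lambda_{h_n}$ are bounded and converge on the dense subspace $\R1+T\cH$. They therefore converge on all of $C^2(K)$. The limit is the required $\Lambda_h$, and it inherits (i) and (ii). The same argument proves (iii).\qed

\subsection{A bound on matrix powers}

The following is a variant of the classical resolvent estimates based on perturbation determinants \cite{GK}.

\begin{lemma}\label{lem:matrix}
Let $A=A_0+B_0$ be a square matrix with spectral radius at most $M$. If $\norm{A_0}\le M$ and $\det(I+B_0^*B_0)\le e^\cD$, then $\norm{A^j}\le2e^{3\cD}(4M+4)^j$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Move the part of $B_0$ with singular values at most one into $A_0$. This gives $A=A_1+B_1$, where $\norm{A_1}\le M+1$ and the singular values of $B_1$ satisfy $\prod_i(1+\sigma_i(B_1))\le e^\cD$. For complex $z$ with $|z|\le r:=1/(2M+2)$, we have $\norm{(I-zA_1)^{-1}}\le2$ and
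\[
I-zA=(I-zA_1)E(z),\qquad E(z)=I-z(I-zA_1)^{-1}B_1.
\]
Since $\sigma_i(E(z))\le1+\sigma_i(B_1)$, every product of singular values of $E(z)$, taken without repetition, is at most $e^\cD$.

The matrix $I-zA$ is invertible on this disk. So $\cD-\log|\det E(z)|$ is nonnegative and harmonic there, with value $\cD$ at zero. Harnack's inequality gives $|\det E(z)|\ge e^{-2\cD}$ for $|z|=r/2$. The norm $\norm{E(z)^{-1}}$ is the product of all singular values but the smallest, divided by $|\det E(z)|$. Hence $\norm{(I-zA)^{-1}}\le2e^{3\cD}$ on this circle, and Cauchy's estimate proves the claim.
\end{proof}

\end{document}
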